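\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=90pt]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ba}{\mathbf{a}}
\DeclareMathOperator{\graph}{graph}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{question*}{Question}
\newtheorem{theoremain}{Theorem}
\renewcommand{\thetheoremain}{\Alph{theoremain}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\begin{document}

\title[No finite criterion for stable intersections]{Cantor sets in higher dimensions:\\ there is no finite criterion for stable intersections}
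\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in dimension at least eight and for every finite $r\ge1$, no finitely verifiable condition characterizes $\cC^r$ stable intersection of regular Cantor sets. To each word in a finitely presented group we attach, by an algorithm, a pair of affine Cantor sets whose intersection is stable exactly when the word is nontrivial. We also prove that stability depends on smoothness at every level: for each real $\rho\ge1$ there is an affine pair in $\R^3$ whose intersection is $\cC^r$ stable if and only if $r>\rho$. Both results come from a study of renormalization at a fixed point where the bunching condition fails. In low regularity, separating the two sets there becomes a problem of homotopy theory. Analogous results are obtained for robust heterodimensional cycles of diffeomorphisms.
\end{abstract}

\maketitle
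\tableofcontents

\section{Introduction}

Many persistent phenomena of non-hyperbolic dynamics can be traced to two Cantor sets that cannot be pulled apart. Newhouse found such pairs on the real line, and used them to show that hyperbolicity is not $\cC^2$ dense among surface diffeomorphisms \cite{N70,N79}. Their relation to homoclinic bifurcations is the subject of \cite{PT}.

A \emph{regular} Cantor set is the attractor of finitely many smooth contractions with disjoint images. Two such sets have \emph{$\cC^r$ stable intersection} if they still meet after every $\cC^r$ small change of their generators (see \S\ref{sec:pre}). Nassiri and Zareh Bidaki \cite{NZ} put forward the following as the basic problem of the subject.

\begin{question*}
Which pairs of regular Cantor sets have stable intersection?
\end{question*}

On the line, Newhouse gave a sufficient condition in terms of thickness. Moreira and Yoccoz \cite{MY} gave a finer one, the existence of a recurrent compact set of relative positions, and showed that it accounts for the generic behavior. Complex counterparts are due to Buzzard \cite{Bu} and to Ara\'ujo, Moreira and Zamudio \cite{AM,AMZ}. In $\R^d$ with $d\geq 2$, Asaoka \cite{As} obtained $\cC^1$ stable intersections from the blenders of Bonatti and D\'iaz \cite{BD96}. The covering criterion of \cite{NZ} extends that of Moreira and Yoccoz to all dimensions, for Cantor sets satisfying a bunching condition. Pairs that are not bunched are singled out there as a major difficulty.

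These conditions are finite certificates. For instance, if an affine pair with rational coefficients satisfies the covering criterion, then by compactness it does so with a set made of finitely many rational boxes, and a finite computation confirms this. For the verification of blenders see \cite{HMT}. One may hope that a sufficiently refined certificate would also be necessary, and so answer the Question. Our main result is that none is. We call a pair \emph{rational} if its generators are affine maps with rational coefficients.

\begin{theoremain}\label{thm:A}
Let $d\ge8$ and $1\le r<\infty$, and let $\Pi$ be a finitely presented group. There is an algorithm which turns each word $\ba$ in the generators of $\Pi$ into a rational pair $(K,K')$ of regular Cantor sets in $\R^d$, with $K\cap K'=\{0\}$, such that:
\begin{enumerate}
\item if $\ba\ne1$ in $\Pi$, the intersection is $\cC^1$ stable;
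\item if $\ba=1$ in $\Pi$, the intersection is not $\cC^r$ stable.
\end{enumerate}
Consequently, no recursively enumerable class of rational pairs in $\R^d$ contains all those with $\cC^1$ stable intersection and only pairs with $\cC^r$ stable intersection.
\end{theoremain}

In particular $\cC^r$ stable intersection is undecidable. More is true: every sufficient condition that can be confirmed by a finite computation, however long, misses some stably intersecting pair. Provability in set theory is such a condition. So if ZFC is consistent, some rational pair has $\cC^1$ stable intersection although ZFC does not prove it.

The second result concerns the role of $r$. By Moreira's theorem \cite{Mo}, no intersection on the line is $\cC^1$ stable, whereas the criteria above give $\cC^{1+\alpha}$ stability for every $\alpha>0$. To our knowledge, $r=1$ was the only regularity at which the answer was known to change. In fact it can change anywhere.

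\begin{theoremain}\label{thm:B}
For every $d\ge3$ and every real $\rho\ge1$ there is a pair of affine Cantor sets in $\R^d$ whose intersection is $\cC^r$ stable if and only if $r>\rho$.
\end{theoremain}

Thus an intersection may survive all small affine perturbations, and all $\cC^{101}$ small ones, and yet be removed by arbitrarily $\cC^{100}$ small ones.

Both phenomena occur for diffeomorphisms. Let $\cW$ be a compact region whose interior contains two hyperbolic basic sets $P$ and $\Lambda$. Assume that their unstable dimensions differ; the difference is called the coindex. They form a \emph{heterodimensional cycle in $\cW$} if $\cW$ contains an orbit going from $P$ to $\Lambda$ and an orbit going from $\Lambda$ to $P$. The cycle is \emph{$\cC^r$ robust} if this remains true for their continuations under all $\cC^r$ small perturbations.

\begin{theoremain}\label{thm:C}\leavevmode
\begin{enumerate}
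\item For every $\rho\ge1$, every manifold of dimension at least $4$ carries a $\cC^\infty$ diffeomorphism with a heterodimensional cycle of coindex one, in a compact region $\cW$, which is $\cC^r$ robust if and only if $r>\rho$.
\item Fix a dimension $\geq 9$ and $1\le r<\infty$. Consider heterodimensional cycles in a finite union $\cW$ of rational boxes, near each of which the diffeomorphism is affine with rational coefficients. The $\cC^r$ robust ones do not form a recursively enumerable class.
\end{enumerate}
\end{theoremain}

The robust cycles of \cite{BD08,LT} are produced by blenders and are $\cC^1$ robust. Berger, Crovisier and Pujals \cite{BCP} ask whether $\cC^r$ and $\cC^1$ robustness agree for certain cycles of surface endomorphisms. Theorem \ref{thm:C} gives a negative answer to the semi-local analogue for diffeomorphisms in dimension four; it does not settle their question.

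Our pairs are special: they meet in a single point and they are not bunched. The theorems make no claim about generic pairs, and they leave the following open.

\begin{problem}
Does a finite criterion characterize $\cC^\infty$ stable intersection? Does one characterize $\cC^{1+\alpha}$ stable intersection of bunched pairs, or of pairs on the line?
\end{problem}

\subsection{The criterion}

Fix integers $k,m,e\ge1$ and a real number $\rho\ge1$, and put $d=k+m+e$. Write points of $\R^d$ as $(x,y,z)\in\R^k\times\R^m\times\R^e$, and set
\[
\xi=(x,y),\qquad A(x,y)=(2^{-1}x,\,2^{-\rho}y),\qquad \D=[-\tfrac12,\tfrac12]^k .
\]
We write $N_\delta(X)$ for the closed $\delta$-neighborhood of $X$ in the maximum norm.

\begin{definition}\label{def:obstacle}
An \emph{obstacle} is a nonempty finite union $O\subset\R^{k+m}$ of rational boxes, together with a rational number $\delta\in(0,\frac1{50}]$, such that
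\[
N_{8\delta}(O)\subset(-1,1)^{k+m}\setminus\{y=0\}.
\]
Put $U=N_{7\delta}(O)$.
\begin{itemize}
\item The obstacle is \emph{blocking} if the image of every continuous map $\Psi:\D\to\R^{k+m}$ with $|\Psi(x)-(x,0)|\le\delta$ meets $\{0\}\cup\bigcup_{n\ge0}A^n(O)$.
\item A \emph{detour} is a continuous, compactly supported function $u:\R^k\to\R^m$ with $u(0)\ne0$ whose graph misses $A^n(U)$ for every $n\in\Z$.
\end{itemize}
\end{definition}

\begin{theoremain}[Topological criterion]\label{thm:D}
To every obstacle one can associate a pair $(K,K')$ of affine Cantor sets in $\R^d$ with $K\cap K'=\{0\}$ and the following properties.
\begin{enumerate}
\item If the obstacle is blocking, the intersection is $\cC^1$ stable.
\item If it has a detour, the intersection is not $\cC^r$ stable for any $1\le r\le\rho$.
\end{enumerate}
When $\rho$ is an integer, the pair is rational and is computed from $(O,\delta)$ by an algorithm.
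\end{theoremain}

\subsection{About the proofs}

The set $K$ is a blender that imitates the plane $\{y=0\}$. The set $K'$ imitates $\{0\}\cup\bigcup_{n\geq 0}A^n(O)$, placed in the plane $\{z=0\}$. The direction $z$ keeps the pieces of $K'$ disjoint and makes the two imitations transverse. In this way the problem becomes that of steering the graph of a function $y=u(x)$ past all the sets $A^n(O)$ and past their limit point.

The map $A^n$ sends the graph of $u$ to that of $2^{-\rho n}u(2^nx)$, whose $\cC^r$ norm is of order $2^{(r-\rho)n}$. For $r=1+\alpha$, the inequality $r>\rho$ is exactly the bunching condition of \cite{NZ} for $A$. When $r>\rho$, a renormalized $\cC^r$ graph is nearly polynomial, and only finitely many parameters matter. When $r<\rho$, any smooth shape can be inserted deep enough at arbitrarily small cost. What can then prevent separation is topology, and we arrange that a detour is a null-homotopy of a prescribed loop.

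The crossing argument of \S\ref{sec:crossing} follows Bonatti--D\'iaz \cite{BD96} and Asaoka \cite{As}, and the map $\chi$ of \S\ref{sec:criterion} is the usual one from the Grobman--Hartman theorem. Dube \cite{Du} and Jolivet and Kari \cite{JK} proved that some exact properties of self-affine sets are undecidable. Their reductions use coincidences that perturbations destroy. Closer in spirit are the work of Franek and Kr\v{c}\'al \cite{FK}, which relates robust solvability of equations to undecidable extension problems, and Krushkal's wild Cantor sets \cite{Kr}, which a fundamental group prevents from being separated by small isotopies.

\subsection*{Organization}
Section \ref{sec:pre} fixes the terminology, and Section \ref{sec:construction} constructs the pair associated with an obstacle. Section \ref{sec:sheets} shows that its perturbations still behave like the sets they imitate. Theorem \ref{thm:D} is proved in Section \ref{sec:criterion}, and Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C} in Section \ref{sec:examples}. The appendix contains a H\"older estimate.

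\section{Preliminaries}\label{sec:pre}

\subsection{Basic notations}
\begin{itemize}
\item Euclidean spaces carry the maximum norm $|\cdot|$, and derivatives carry the associated operator norms. We write $\one=(1,\dots,1)$.
\item A box is a product of compact intervals. It is rational if their endpoints are. We put $J=[-1,1]^d$ and $I=[-2,2]^d$.
\item Let $r=\ell+\alpha$ with $\ell$ an integer and $0\le\alpha<1$. If $\alpha>0$, then $[u]_r$ is the $\alpha$-H\"older constant of $D^\ell u$. The norm $\|u\|_{\cC^r}$ is the sum of the suprema of $|D^ju|$, $0\le j\le\ell$, and of $[u]_r$ when $\alpha>0$.
\item A word $w$ has length $|w|$, and $w|j$ is its prefix of length $j$. The word $0^n$ consists of $n$ zeros.
\end{itemize}

\subsection{Regular Cantor sets}
Our Cantor sets are generated by finitely many, and at least two, contracting embeddings $f_i:I\to\operatorname{int}I$ with disjoint images. The Cantor set is the unique nonempty compact set $K=\bigcup_if_i(K)$. This is the full shift case of the definition in \cite{NZ}. A pair $(K,K')$ has \emph{$\cC^r$ stable intersection} if there is $\varepsilon>0$ such that $\tilde K\cap\tilde K'\neq\emptyset$ whenever the generators of $\tilde K,\tilde K'$ are $\varepsilon$-close in $\cC^r$ to those of $K,K'$. The domain $I$ plays no role, since a perturbation defined near $K$ extends to $I$ by a cutoff. Stability in $\cC^r$ implies stability in $\cC^{r'}$ for all $r'>r$.

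For Theorem \ref{thm:C} we must allow the perturbation to vary from step to step. Let $(f_i)$ be affine contractions with $f_i(J)\subset\operatorname{int}J$.

\begin{definition}
An \emph{$\varepsilon$-perturbation of class $\cC^r$} of $(f_i)$ is a family of maps $F_w:\R^d\to\R^d$, indexed by nonempty words, such that $\|F_{wi}-f_i\|_{\cC^r}\le\varepsilon$ for all words $w$ and letters $i$. We put $F^w=F_{w|1}\circ F_{w|2}\circ\dots\circ F_w$, and let $F^\emptyset$ be the identity. The \emph{limit set} is
\[
\tilde K=\bigcap_{n\ge0}\ \bigcup_{|w|=n}F^w(J).
\]
\end{definition}

A small perturbation $(\tilde f_i)$ on $I$ gives such a family. One multiplies $\tilde f_i-f_i$ by a fixed cutoff equal to $1$ on $J$, and the limit set is the attractor of $(\tilde f_i)$.

\subsection{Two facts from logic}
A set of finite objects is \emph{recursively enumerable} if some algorithm halts exactly on its elements. We use two classical theorems.

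By the theorem of Novikov and Boone \cite[Chapter 12]{Ro}, there is a finitely presented group for which no algorithm decides whether a word is trivial. The trivial words can be enumerated, so the nontrivial ones do not form a recursively enumerable set.

By Tarski's theorem \cite{Ta}, an algorithm decides every first order statement about polynomial inequalities over $\R$ with rational coefficients. In particular, it decides inclusions between semialgebraic sets defined over $\mathbb Q$.

\section{The Cantor sets of an obstacle}\label{sec:construction}

\subsection{The generators}
Fix an obstacle $(O,\delta)$. Note that
\begin{equation}\label{eq:U}
|x|<1\quad\text{and}\quad\delta<|y|<1\qquad\text{on }U.
\end{equation}

Let $C=[-\frac7{10},\frac7{10}]^{k+e}$. Let $c_i$ run through $\{0,\pm\frac12\}^{k+e}$, with $c_0=0$, and put
\[
g_i(x,z)=\tfrac25(x,z)+c_i .
\]
Next choose a rational point $o\in O$, and rational points $c'_1,\dots,c'_N$ of $N_{4\delta}(O)$ which are $\delta^2$-dense in that set. Put
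\[
g'_0=A,\qquad g'_i(\xi)=\delta(\xi-o)+c'_i\quad(1\le i\le N).
\]
The sets $g_i(C)$ cover $[-0.78,0.78]^{k+e}$, and $g'_i(N_\delta(O))$ contains $N_{\delta^2}(c_i')$ for $i\geq1$. So we have the covering conditions
\begin{equation}\label{eq:cover}
N_{4\delta}(C)\subset\bigcup_ig_i(N_\delta(C)),\qquad N_{4\delta}(O)\subset\bigcup_ig'_i(N_\delta(O)).
\end{equation}
Moreover $g'_i([-2,2]^{k+m})\subset U$ for $i\ge1$.

Choose the following constants, in this order.
\begin{itemize}
\item $\beta=2^{-\lceil\rho\rceil-2}\delta$. All the maps $g_i^{-1}$ and $(g'_i)^{-1}$ are $(2\beta)^{-1}$-Lipschitz.
\item An integer $L\ge\rho+3$ with $(3/5)^L\le\delta\beta/2$, and $\sigma=\delta\beta^L/10$.
\item Distinct rationals $b_i\in[-\sigma,\sigma]$ with $b_0=0$, and distinct rationals $b'_i\in[-\sigma,\sigma]$ with $b'_0=0$.
\item A rational $\tau\in(0,\beta^L/2]$ such that $5\tau\le|b_i-b_j|$ and $5\tau\le|b'_i-b'_j|$ for $i\ne j$. In particular $\tau\le\sigma$.
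\end{itemize}
These choices give
\begin{equation}\label{eq:rates}
\sigma(2\tau)^j\beta^{-n-1}\le\delta/10\qquad\text{whenever }n<L(j+1).
\end{equation}

Define $K$ and $K'$ by the generators
\begin{align*}
f_i&:\quad (x,z)\mapsto g_i(x,z),\qquad y\mapsto\tau y+b_i\one,\\
f'_i&:\quad (x,y)\mapsto g'_i(x,y),\qquad z\mapsto\tau z+b'_i\one .
\end{align*}
These maps send $I$ and $J$ into their interiors. In each system the images of $I$ are disjoint, by the choice of $\tau$. If $\rho$ is an integer, all the data are rational and can be computed from $(O,\delta)$.

\subsection{Position near the origin}

\begin{lemma}\label{lem:position}\leavevmode
\begin{enumerate}
\item If $(x,y,z)\in K$ and $|(x,z)|\le2^{-n}$ for some $n\geq0$, then $|y|\le\delta\beta^n/2$.
\item If $(\xi,z)\in K'\setminus\{0\}$, then $\xi\in A^n(U)$ and $|z|\le2^{-n}$ for some $n\ge0$.
\end{enumerate}
In particular $K\cap K'=\{0\}$.
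\end{lemma}

\begin{proof}
A nonzero point of $K$ lies in $f_0^j(f_i(K))$ for some $j\ge0$ and $i\ne0$. On $f_i(K)$ we have $|y|\le2\sigma$ and $|(x,z)|\ge\frac1{10}$. So the point satisfies $|y|\le2\sigma\tau^j$ and $|(x,z)|\ge2^{-2j-4}$. Hence $n\le2j+4$, and
\[
|y|\le2\sigma\beta^{2j}\le2\sigma\beta^{n-4}\le\delta\beta^n/2 .
\]
A nonzero point of $K'$ lies in $(f'_0)^n(f'_i(K'))$ for some $n\geq0$ and $i\ne0$, which gives (2). By \eqref{eq:U} such a point has $|(x,z)|\le2^{-n}$ and $|y|>\delta2^{-\rho n}$, so by (1) it is not in $K$. The origin is fixed by $f_0$ and $f_0'$.
\end{proof}

\section{Convergent sheets}\label{sec:sheets}

Throughout this section $(F_w)$ and $(F'_w)$ are $\varepsilon$-perturbations of class $\cC^1$ of the two systems, with $\varepsilon\le\tau$. Their limit sets are $\tilde K$ and $\tilde K'$. All these maps are $\frac35$-Lipschitz and send $J$ into itself.

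\subsection{Sheets of a perturbed system}
We state the next lemma for the first system, with $v=(x,z)$ and $\zeta=y$. It holds with the same proof for the second one, with $v=(x,y)$, $\zeta=z$ and $O$ in place of $C$. The corresponding objects are then written with primes.

\begin{lemma}\label{lem:sheets}
For every word $w$ there are a homeomorphism $G_w$ and a $\frac12$-Lipschitz function $u_w$, defined for all $v$, such that $F^w(v,0)=(G_w(v),u_w(G_w(v)))$. They have the following properties.
\begin{enumerate}
\item $G_w^{-1}$ is $\beta^{-|w|}$-Lipschitz.
\item If $F^w(v,\zeta)=(v',\zeta')$, then $|G_w^{-1}(v')-v|\le|\zeta|/2$ and $|\zeta'-u_w(v')|\le(2\tau)^{|w|}|\zeta|$.
\item $|u_{wi}-u_w|\le2\sigma(2\tau)^{|w|}$ for every letter $i$.
\item If $G_w^{-1}(v')\in N_{4\delta}(C)$, then $G_{wi}^{-1}(v')\in N_{2\delta}(C)$ for some letter $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F$ be one of the maps $F_w$. Let $(a,b)$ be the difference of two points, and $(a',b')$ the difference of their images. Call $(a,b)$ vertical if $|a|\le|b|/2$.

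If $(a,b)$ is not vertical, then $|b|<2|a|$, and so
\begin{equation}\label{eq:cone}
|a'|\ge(2\beta-2\varepsilon)|a|\ge\beta|a|,\qquad|b'|\le2(\tau+\varepsilon)|a|\le|a'|/2 .
\end{equation}
In particular $(a',b')$ is not vertical. If $(a,b)$ is vertical, then $|b'|\le2\tau|b|$.

Let $u$ be a $\frac12$-Lipschitz function. The first component of $F(v,u(v))$ is some $g_i(v)$ plus an $\varepsilon$-Lipschitz map, so it is a homeomorphism in $v$. By \eqref{eq:cone}, $F(\graph u)$ is again the graph of a $\frac12$-Lipschitz function. Induction gives $G_w$, $u_w$ and (1).

In (2), the images of $(v,\zeta)$ and $(G_w^{-1}(v'),0)$ under $F^w$ have a vertical difference. Hence the difference is vertical at every earlier step, and both estimates follow.

The second component of $F_{wi}(v,0)$ has norm at most $\sigma+\varepsilon\le2\sigma$. Since $F^{wi}=F^w\circ F_{wi}$, item (3) follows from (2).

For (4), let $v=G_w^{-1}(v')$. By \eqref{eq:cover} there is $i$ with $g_i^{-1}(v)\in N_\delta(C)$. Let $v''=G_{wi}^{-1}(v')$. By (2), the first component of $F_{wi}(v'',0)$ is within $\sigma$ of $v$. Thus $|g_i(v'')-v|\le2\sigma$, and $|v''-g_i^{-1}(v)|\le\sigma/\beta\le\delta$.
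\end{proof}

By (3), along any infinite word $\omega$ the functions $u_{\omega|j}$ converge uniformly to a $\frac12$-Lipschitz function $u_\omega$, and
\begin{equation}\label{eq:limit}
|u_\omega-u_{\omega|j}|\le4\sigma(2\tau)^j,\qquad|u_\omega|\le4\sigma .
\end{equation}

\subsection{Crossing sheets}\label{sec:crossing}
Let $u(x,z)$ and $u'(x,y)$ be $\frac12$-Lipschitz. By the contraction principle, for each $x$ there is a unique point $q(x;u,u')=(x,y,z)$ with $y=u(x,z)$ and $z=u'(x,y)$. It depends continuously on $x$. It moves by at most $2\eta$ when $u$ and $u'$ are changed by at most $\eta$.

\begin{lemma}\label{lem:crossing}
Let $w,w'$ be words whose lengths $j,n$ satisfy $j\le n<L(j+1)$. Suppose that for some $x$ the point $(x,y,z)=q(x;u_w,u'_{w'})$ satisfies
\[
G_w^{-1}(x,z)\in N_{4\delta}(C),\qquad(G'_{w'})^{-1}(x,y)\in N_{4\delta}(O).
\]
Then $\tilde K\cap\tilde K'\ne\emptyset$.
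\end{lemma}

\begin{proof}
By Lemma \ref{lem:sheets}(4) there are letters $i,i'$ with $G_{wi}^{-1}(x,z)\in N_{2\delta}(C)$ and $(G'_{w'i'})^{-1}(x,y)\in N_{2\delta}(O)$. By Lemma \ref{lem:sheets}(3), the point $q(x;u_{wi},u'_{w'i'})$ is within $4\sigma(2\tau)^j$ of $(x,y,z)$. The maps $G_{wi}^{-1}$ and $(G'_{w'i'})^{-1}$ are $\beta^{-n-1}$-Lipschitz, so by \eqref{eq:rates} they magnify this distance to at most $\delta$. Hence $wi$ and $w'i'$ satisfy the hypotheses again, and we can continue indefinitely.

At each stage the crossing point lies in $F^w(J)\cap(F')^{w'}(J)$. These nonempty compact sets are nested, and their intersection is contained in $\tilde K\cap\tilde K'$.
\end{proof}

\subsection{Reduction to a graph}\label{sec:reduction}
For each $n\ge0$ the family $(F'_{0^nw})_w$ is again an $\varepsilon$-perturbation. Let $h_n:\R^{k+m}\to\R^e$ be its limit function along the infinite word $00\cdots$. Then $|h_n|\le4\sigma$, and passing to the limit in the definition gives $F'_{0^n}(\graph h_n)=\graph h_{n-1}$ for $n\ge1$. Define homeomorphisms $B_n$ of $\R^{k+m}$ by
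\[
F'_{0^n}(\xi,h_n(\xi))=\big(B_n(\xi),h_{n-1}(B_n(\xi))\big),\qquad B^n=B_1\circ\dots\circ B_n ,
\]
with $B^0$ the identity. The map $B_n-A$ is bounded by $\varepsilon$ and is $\varepsilon$-Lipschitz. So the sets $B^n([-1,1]^{k+m})$ are nested, have diameter at most $2(3/5)^n$, and shrink to a point $\xi_*=(x_*,y_*)$ with $|\xi_*|\le2\varepsilon$. Put $z_*=h_0(\xi_*)$. The point $(\xi_*,z_*)$ lies in $(F')^{0^n}(J)$ for all $n$, hence in $\tilde K'$.

Since $(x_*,z_*)\in C$, Lemma \ref{lem:sheets}(4) provides an infinite word $\omega$ such that
\begin{equation}\label{eq:omega}
G_{\omega|j}^{-1}(x_*,z_*)\in N_{2\delta}(C)\qquad\text{for all }j\ge0 .
\end{equation}
It follows that $(x_*,u_\omega(x_*,z_*),z_*)\in\tilde K$. Let $\varphi(x)$ be the $y$-coordinate of $q(x;u_\omega,h_0)$, and let $\Gamma\subset\R^{k+m}$ be the graph of $\varphi$ over $\D$. The function $\varphi$ is continuous and $|\varphi|\le4\sigma$.

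\begin{proposition}\label{prop:graph}
If $\tilde K\cap\tilde K'=\emptyset$, then $\Gamma$ misses $\xi_*$ and all the sets $B^n(N_\delta(O))$, $n\ge0$.
\end{proposition}

\begin{proof}
If $\xi_*\in\Gamma$, then $y_*=u_\omega(x_*,z_*)$, so $(\xi_*,z_*)$ lies in both limit sets.

Suppose now that $\xi_0=(x_0,\varphi(x_0))\in\Gamma$ equals $B^n(\xi_1)$, with $\xi_1\in N_\delta(O)$. Put $z_0=h_0(\xi_0)$, so that $(\xi_0,z_0)=q(x_0;u_\omega,h_0)$. We apply Lemma \ref{lem:crossing} with
\[
w'=0^n,\qquad j=\lfloor n/L\rfloor,\qquad w=\omega|j .
\]
Since $(\xi_0,z_0)=(F')^{w'}(\xi_1,h_n(\xi_1))$, Lemma \ref{lem:sheets}(2) gives
\[
(G'_{w'})^{-1}(\xi_0)\in N_{2\delta}(O).
\]
We also have
\[
G_w^{-1}(x_0,z_0)\in N_{3\delta}(C).
\]
For $j=0$ this holds because $x_0\in\D$ and $|z_0|\le4\sigma$. For $j\ge1$ it follows from \eqref{eq:omega}, Lemma \ref{lem:sheets}(1) and
\[
|(x_0,z_0)-(x_*,z_*)|\le|\xi_0-\xi_*|\le2(3/5)^{Lj}\le\delta\beta^j .
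\]

By \eqref{eq:limit}, the point $q(x_0;u_w,u'_{w'})$ is within $8\sigma(2\tau)^j$ of $(\xi_0,z_0)$. By \eqref{eq:rates}, the maps $G_w^{-1}$ and $(G'_{w'})^{-1}$ magnify this distance to at most $\delta$. So Lemma \ref{lem:crossing} applies, and the limit sets meet.
\end{proof}

\begin{remark}\label{rem:offsets}
Of the numbers $b_i$, this section uses only the bound $|b_i|\le\sigma$. It remains valid, and so do Propositions \ref{prop:blocking} and \ref{prop:gates} below, if all $b_i$ in the first system are replaced by $0$.
\end{remark}

\section{The topological criterion}\label{sec:criterion}

Theorem \ref{thm:D} follows from Section \ref{sec:construction} and the two propositions below.

\subsection{Blocking obstacles}

\begin{proposition}\label{prop:blocking}
If the obstacle is blocking, then the limit sets of any two $\tau$-perturbations of class $\cC^1$ of the two systems intersect.
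\end{proposition}

\begin{proof}
Suppose that they do not. We use the notation of \S\ref{sec:reduction}, with $\varepsilon=\tau$. For $\xi\in\R^{k+m}$ put $\xi_n=(B^n)^{-1}(\xi)$. Then $|\xi_{n}-A\xi_{n+1}|\le\varepsilon$, so
\[
|A^i\xi_{n+i}-A^{i+1}\xi_{n+i+1}|\le2^{-i}\varepsilon\qquad(n,i\geq0).
\]
Thus $\chi(\xi)=\lim_{n\to\infty} A^n\xi_n$ exists and is continuous in $\xi$, and
\[
|A^{-n}\chi(\xi)-\xi_n|\le2\varepsilon\qquad\text{for all }n\ge0 .
\]
If $\chi(\xi)\in A^n(O)$, it follows that $\xi\in B^n(N_\delta(O))$. If $\chi(\xi)=0$, then all $\xi_n$ lie in the unit cube, so $\xi=\xi_*$. By Proposition \ref{prop:graph}, the map
\[
\Psi(x)=\chi(x,\varphi(x)),\qquad x\in\D,
\]
therefore misses $\{0\}\cup\bigcup_{n\ge0}A^n(O)$. But $|\Psi(x)-(x,0)|\le4\sigma+2\varepsilon\le\delta$, which contradicts the blocking property.
\end{proof}

\subsection{Detours}\label{sec:detours}

\begin{proposition}\label{prop:detour}
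If the obstacle has a detour and $1\le r\le\rho$, then $K$ and $K'$ can be separated by smooth perturbations of their generators which are arbitrarily small in $\cC^r$.
\end{proposition}

\begin{proof}
For $\rho'\in[\rho,\rho+1]$ put
\[
A_{\rho'}(x,y)=(2^{-1}x,2^{-\rho'}y),\qquad Z_{\rho'}=\{0\}\cup\bigcup_{n\in\Z}A_{\rho'}^n(U).
\]
By \eqref{eq:U}, a compact set not containing the origin can meet $A_{\rho'}^n(U)$ only for $n$ in a finite range, which does not depend on $\rho'$. Hence $Z_{\rho'}$ is closed. For the same reason, a compact set that misses $Z_\rho$ has a neighborhood that misses $Z_{\rho'}$ for all $\rho'$ near $\rho$.

Apply this to the graph of the detour over a cube containing its support in the interior. Note that $Z_{\rho'}$ meets $\{y=0\}$ only at the origin. After smoothing, we obtain a compactly supported $\cC^\infty$ function $u$ with $u(0)\neq0$ whose whole graph misses $Z_{\rho'}$, for all $\rho'$ near $\rho$.

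Fix such a $\rho'>\rho$, as close to $\rho$ as we wish. Let $K'_{\rho'}$ be obtained by replacing $A$ with $A_{\rho'}$ in the generator $f'_0$. Put
\begin{equation}\label{eq:shear}
\psi_n(x)=2^{-\rho'n}u(2^nx),\qquad\Phi_n(x,y,z)=(x,y+\psi_n(x),z).
\end{equation}
Then $\|\psi_n\|_{\cC^r}=O(2^{(r-\rho')n})\to0$. The Cantor set $\Phi_n(K)$ is generated by the maps $\Phi_nf_i\Phi_n^{-1}$. Such a map differs from $f_i$ only in the $y$-component, by $\psi_n(\frac25x+\mathrm{const})-\tau\psi_n(x)$. So it tends to $f_i$ in $\cC^r$. It remains to show that $\Phi_n(K)\cap K'_{\rho'}=\emptyset$ for large $n$.

Suppose that $(x,y,z)\in K$ and $\Phi_n(x,y,z)\in K'_{\rho'}$. If this last point is the origin, then $x=0$ and $z=0$. Lemma \ref{lem:position}(1) then gives $y=0$, so $u(0)=0$, which is false. So Lemma \ref{lem:position}, whose second item also holds for $K'_{\rho'}$ and $A_{\rho'}$, gives $j\ge0$ with
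\[
(x,y+\psi_n(x))\in A_{\rho'}^j(U),\qquad|y|\le\delta\beta^j/2 .
\]
We have $\beta\le2^{-\rho'-1}$, so \eqref{eq:U} forces $|\psi_n(x)|>\delta2^{-\rho'j}/2$. Therefore $2^nx$ lies in the support of $u$, and $j\ge n-n_0$ for a constant $n_0$ depending only on $u$ and $\delta$. Applying $A_{\rho'}^{-n}$ we find
\[
\big(2^nx,\;u(2^nx)+2^{\rho'n}y\big)\in Z_{\rho'},\qquad2^{\rho'n}|y|\le\beta^{-n_0}2^{-n}.
\]
The graph of $u$ over its support is at a positive distance from $Z_{\rho'}$. So this is impossible for large $n$.
\end{proof}

\section{Examples of stably intersecting Cantor sets}\label{sec:examples}

\subsection{The word problem: proof of Theorem \ref{thm:A}}\label{sec:word}
Take $k=2$, $m=5$, $e=d-7$, and an integer $\rho\ge r$.

Let $X$ be a finite connected simplicial complex of dimension at most $2$ with fundamental group $\Pi$. By general position it embeds linearly in $\R^5$, with rational vertices. After a rational homothety and translation, we may assume that $X\subset[-1,1]^5$ and that some vertex $p$ has $|p|=1$. Fix a rational $\eta>0$ such that $V=\{\dist(\cdot,X)<\eta\}$ retracts onto $X$. Fix also edge loops with a common base point which represent the generators of $\Pi$. These data do not depend on the word.

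Given a word $\ba$, concatenate the corresponding loops. This gives a piecewise linear map $\gamma:\{x\in\R^2:|x|=1\}\to X$ with rational data, which is null-homotopic exactly when $\ba=1$. Define
\[
\hat\gamma(x)=|x|^\rho\,\gamma(x/|x|),\quad \hat\gamma(0)=0,\qquad
\Theta(x,y)=\frac{y+\hat\gamma(x)}{\max\{|x|^\rho,\;|y+\hat\gamma(x)|\}} .
\]
The map $\Theta:\R^7\setminus\{0\}\to[-1,1]^5$ is continuous and onto, and
\[
\Theta\circ A=\Theta,\qquad\Theta(x,0)=\gamma(x/|x|).
\]
Put
\[
S=\big\{\tfrac38\le\max\{|x|,|y|^{1/\rho}\}\le\tfrac34\big\},\qquad Y=S\setminus\Theta^{-1}(V),\qquad E=\{0\}\cup\Theta^{-1}(X).
\]
The set $E$ is closed and $A$-invariant. It contains $\{y=0\}$ but not all of $(-1,1)^7$. The set $Y$ is compact, lies in $(-1,1)^7$ and misses $E$. So there is an obstacle $(O,\delta)$ such that
\begin{equation}\label{eq:choice}
Y\subset O,\qquad N_{8\delta}(O)\cap E=\emptyset,\qquad\delta\le(3/4)^\rho,\qquad\Theta\big(N_\delta(\partial\D\times\{0\})\big)\subset V .
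\end{equation}
All the sets involved are semialgebraic over $\mathbb Q$, with descriptions computable from $\ba$. By Tarski's theorem we can test the candidates $(O,\delta)$ one after another until we find an obstacle satisfying \eqref{eq:choice}. Let $(K,K')$ be the rational pair that Theorem \ref{thm:D} associates with it.

\smallskip
\emph{If $\ba\ne1$, the obstacle is blocking.} Otherwise there is a continuous map $\Psi$, within $\delta$ of the inclusion of $\D\times\{0\}$, which misses $\{0\}\cup\bigcup_{n\ge0}A^n(O)$. Each value of $\Psi$ is nonzero and has $\max\{|x|,|y|^{1/\rho}\}\le\frac34$. So it lies in $A^n(S)$ for some $n\ge0$, and it does not lie in $A^n(Y)$. Hence $\Theta\circ\Psi$ maps $\D$ into $V$. By the last condition in \eqref{eq:choice}, its restriction to $\partial\D$ is homotopic in $V$ to $x\mapsto\gamma(2x)$. Thus $\gamma$ is null-homotopic in $V$, and therefore in $X$, a contradiction.

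\smallskip
\emph{If $\ba=1$, there is a detour.} Since $\gamma$ is null-homotopic and $X$ is connected, there is a continuous map $H:\R^2\to X$ with $H(x)=\gamma(x/|x|)$ for $|x|\ge1$ and $H(x)=p$ for $|x|\le\frac12$. Put
\[
u(x)=\max\{|x|,\tfrac12\}^\rho\,H(x)-\hat\gamma(x).
\]
Then $u(x)=0$ for $|x|\ge1$, and $u(0)=2^{-\rho}p\ne0$. Using $|H|\le1$ and $|p|=1$, we get $\Theta(x,u(x))=H(x)$ for all $x$. So the graph of $u$ lies in $E$, which misses every $A^n(U)$.

\smallskip
Items (1) and (2) now follow from Theorem \ref{thm:D}. A class as in the last assertion would contain $(K,K')$ exactly when $\ba\ne1$. The nontrivial words would then be recursively enumerable, which fails for the group of Novikov and Boone. \qed

\subsection{Critical regularity: proof of Theorem \ref{thm:B}}\label{sec:gates}
Take $k=m=1$, $e=d-2$, and put $\ell=\lfloor\rho\rfloor$ and $T=[0.4,0.5]\subset\D$. There is $M\ge1$, depending only on $\ell$, such that
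\begin{equation}\label{eq:remez}
\|\phi\|_{\cC^\ell(\D)}\le M\Big(\sup_T|\phi|+[\phi]_r\Big)
\end{equation}
for all $r\in(\ell,\ell+1)$ and $\phi\in\cC^r(\D)$. Indeed, $\phi$ differs from its Taylor polynomial of degree $\ell$ by $O([\phi]_r)$ in $\cC^\ell(\D)$, and all norms on such polynomials are equivalent. Choose rationals
\[
0<c<\frac{2^{-\rho}}{8M},\qquad0<\delta<\min\Big\{\frac c{10},\frac1{200}\Big\},\qquad\text{and let}\quad O=T\times\{c\le|y|\le\tfrac12\}.
\]
The obstacle $O$ is a gate, made of one rectangle on each side of the $x$-axis.

There is a detour. Let $u$ be continuous, equal to $1$ for $|x|\le0.3$ and to $0$ for $|x|\ge0.35$. On $U$ we have $0.35<x<0.6$ and $0<|y|<1$. For $n\le0$, the set $A^n(U)$ lies over the region where $u=0$, and it has $y\ne0$. For $n\ge1$, it lies over the region where $u=1$, and it has $|y|<1$. By Theorem \ref{thm:D}, the intersection is not $\cC^r$ stable for $r\le\rho$.

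The next proposition gives stability for $\rho<r<\ell+1$, hence for all $r>\rho$, and so completes the proof.

\begin{proposition}\label{prop:gates}
For this obstacle and $\rho<r<\ell+1$, there is $\varepsilon>0$ such that the limit sets of any two $\varepsilon$-perturbations of class $\cC^r$ intersect.
\end{proposition}

\begin{proof}
We use the notation of \S\ref{sec:reduction}. Since $r\le L$, we have $\tau\beta^{-r}\le\frac12$. By Lemma \ref{lem:holder}, for any $\eta\in(0,1)$ and all small $\varepsilon$, the graph transforms of the maps $F_w$ and $F'_w$ preserve the bounds
\[
|D^ju|\le2\eta\quad(1\le j\le\ell),\qquad[u]_r\le2\eta .
\]
These bounds hold for $u=0$ and pass to uniform limits. So they hold for $u_\omega$ and for all $h_n$. The function $\varphi$ is defined implicitly by $y=u_\omega(x,h_0(x,y))$, hence $[\varphi]_r\to0$ as $\varepsilon\to0$. Also, $B_n-A$ is the $\xi$-component of $(F'_{0^n}-f'_0)(\xi,h_n(\xi))$. So $\|B_n^{-1}-A^{-1}\|_{\cC^r}\to0$ as $\varepsilon\to0$, uniformly in $n$.

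Suppose that the limit sets are disjoint. We claim that, if $\varepsilon$ is small, then for every $n\geq0$ the set $(B^n)^{-1}(\Gamma)$ contains the graph of a function $\varphi_n$ on $\D$ with
\[
|\varphi_n|\le\tfrac12,\qquad[\varphi_n]_r\le c .
\]
This holds for $\varphi_0=\varphi$. Assume it for $n$. By Proposition \ref{prop:graph} the graph of $\varphi_n$ misses $O$, so $|\varphi_n|<c$ on $T$. By \eqref{eq:remez}, $\|\varphi_n\|_{\cC^\ell}\le2Mc$. Apply Lemma \ref{lem:holder} to the perturbation $B_{n+1}^{-1}$ of $A^{-1}$, with $\eta=(1-2^{\rho-r})c$. It gives $\varphi_{n+1}$ with
\[
|\varphi_{n+1}|\le2^{\rho}\cdot2Mc+\eta\le\tfrac12,\qquad[\varphi_{n+1}]_r\le2^{\rho-r}c+\eta= c .
\]
The smallness required of $\varepsilon$ does not depend on $n$, so the claim follows.

Thus the compact set $\Gamma$ meets $B^n([-1,1]^2)$ for every $n$, and so it contains $\xi_*$. This contradicts Proposition \ref{prop:graph}.
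\end{proof}

\subsection{Heterodimensional cycles: proof of Theorem \ref{thm:C}}
Start from an obstacle and its second system $(f'_i)$. When choosing the numbers $b_i'$ and $\tau$, include one spare number $b'_*$, and put $f'_*(\xi,z)=(g'_1(\xi),\tau z+b'_*\one)$.

Let $R_0$ and $R_1$ be two disjoint translates of $I\times[-1,1]$ in $\R^{d+1}$, by rational vectors. Each has coordinates $(q,t)=(x,y,z,t)$ measured from its center. Define $f$ on a finite union $\cW$ of boxes as follows.
\begin{itemize}
\item[(a)] For $i\in\{0,\dots,N,*\}$, on $W_i=f'_i(I)\times[-1,1]\subset R_0$ let
\[
f(q,t)=\big((f'_i)^{-1}(q),\ \tau t+\tfrac12+b'_i\big).
\]
The image is taken in $R_0$ if $i\ne*$, and in $R_1$ if $i=*$.
\item[(b)] The box $\{|(x,z)|\le\frac12\}\subset R_1$ is mapped into $R_1$ by $(x,z)\mapsto4(x,z)$ and $(y,t)\mapsto\frac14(y,t)$.
\item[(c)] The box $\{|(x,z)-\frac32\one|\le\frac14\}\subset R_1$ is mapped into $R_0$ by $(x,z)\mapsto8((x,z)-\frac32\one)$ and $(y,t)\mapsto\frac14(y,t)$.
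\end{itemize}
The boxes are disjoint, their images are disjoint, and the maps preserve orientation. By the disc theorem \cite{Pa}, $f$ extends to a compactly supported $\cC^\infty$ diffeomorphism of $\R^{d+1}$ which is affine near each box. It can thus be placed in any manifold of dimension $d+1$.

The maximal invariant set $\Lambda$ of $W_0\cup\dots\cup W_N$ is a horseshoe of unstable dimension $d$. The center $P$ of $R_1$ is a saddle of unstable dimension $d-m$. Through $W_*$, the unstable set of $\Lambda$ crosses $W^s(P)$ transversally along an orbit in the interior of $\cW$, and this connection is $\cC^1$ robust. Through (c), $W^u(P)$ contains the disc $\{y=0,\,t=0\}$ of $R_0$, whose center lies in $W^s(\Lambda)$. So $P$ and $\Lambda$ form a cycle of coindex $m$ in $\cW$.

\smallskip
\emph{A detour breaks the cycle when $r\le\rho$.} Take $\rho'$, $\psi_n$ and $\Phi_n$ as in \S\ref{sec:detours}. Replace $A$ by $A_{\rho'}$ in the branch on $W_0$, and follow the branch (c) by $\Phi_n\times\mathrm{Id}$. Using fixed cutoffs, this is done by an arbitrarily $\cC^r$ small perturbation of $f$ which leaves the other branches unchanged.

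An orbit in $\cW$ which leaves $P$ passes through (c), and arrives at a point of $R_0$ with $\xi\in\graph\psi_n$. If it then stays in $W_0$ forever, $\xi=0$. If it stays there for $j$ steps and then enters another $W_i$, then $\xi\in A_{\rho'}^j(U)$. Both cases are excluded, because $\graph\psi_n=A_{\rho'}^n(\graph u)$ misses $Z_{\rho'}$. So no orbit in $\cW$ goes from $P$ to the continuation of $\Lambda$.

\smallskip
\emph{The cycle is $\cC^r$ robust if $r=1$ and the obstacle is blocking, or if $r$ and the obstacle are as in Proposition \ref{prop:gates}.} Let $\tilde f$ be $\cC^r$ close to $f$, with continuations $\tilde P$ and $\tilde\Lambda$. By the unstable manifold theorem, $W^u(\tilde P)$ contains a disc
\[
\Delta=\{y=a(x,z),\ t=s(x,z),\ |(x,z)|\le1\}\subset R_0 ,
\]
whose backward orbit stays in $\cW$. Here $a$ and $s$ may be taken to be $\cC^r$ small functions on all of $\R^{k+e}$.

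For $0\le i\le N$, use a cutoff to extend the restriction of $\tilde f$ to the box $f'_i([-\frac32,\frac32]^d)\times[-\frac34,\frac34]$. This gives a diffeomorphism $\tilde f_i$ of $\R^{d+1}$ which is uniformly $\cC^r$ close to the affine branch. Define functions $s_w:\R^d\to[-\frac34,\frac34]$ and maps $F'_w$ by
\[
s_\emptyset(q)=s(x,z),\qquad\graph s_{wi}=\tilde f_i(\graph s_w),\qquad
F'_{wi}(q)=\operatorname{pr}_q\tilde f_i^{-1}(q,s_{wi}(q)).
\]
The functions $s_w$ are well defined and uniformly bounded in $\cC^r$. For $r=1$ this is the computation \eqref{eq:cone}, and otherwise it is Lemma \ref{lem:holder}. Hence $(F'_w)$ is a small perturbation of class $\cC^r$ of $(f'_i)$. If $q$ is in its limit set, the forward orbit of $(q,s_\emptyset(q))$ under $\tilde f$ stays in $W_0\cup\dots\cup W_N$, so it converges to $\tilde\Lambda$.

For the first system take all $b_i=0$, as Remark \ref{rem:offsets} allows. Conjugate its generators by $(x,y,z)\mapsto(x,y+a(x,z),z)$. This gives a small perturbation of class $\cC^r$ whose limit set lies in $J\cap\{y=a(x,z)\}$. By Proposition \ref{prop:blocking} or \ref{prop:gates}, the two limit sets have a common point $q$. Then $(q,s_\emptyset(q))\in\Delta$, and its orbit goes from $\tilde P$ to $\tilde\Lambda$ inside $\cW$.

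\smallskip
The obstacle of \S\ref{sec:gates} now gives item (1). With the obstacles of \S\ref{sec:word}, the boxes and branches are rational and are computed from $\ba$, and the cycle is $\cC^r$ robust exactly when $\ba\ne1$. This gives item (2). \qed

\appendix
\section{A graph transform estimate}

The following estimate is a form of the standard one behind the $\cC^r$ section theorem \cite{HPS}.

\begin{lemma}\label{lem:holder}
Let $r=\ell+\alpha$ with $\ell\ge1$ and $0<\alpha<1$. Let $f(v,\zeta)=(g(v),\lambda\zeta+b)$, where $g$ is affine and invertible and $\lambda>0$. Let $\Omega,\Omega'$ either both be the whole $v$-space, or be boxes with $\Omega'\subset\operatorname{int}g(\Omega)$. For all $R,\eta>0$ there is $\varepsilon>0$ with the following property.

If $\|F-f\|_{\cC^r}\le\varepsilon$ and $u$ is a function on $\Omega$ with $\|Du\|_{\cC^{r-1}}\le R$, then $F(\graph u)$ contains the graph of a function $\hat u$ on $\Omega'$ such that
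\[
\|\hat u-(\lambda\,u\circ g^{-1}+b)\|_{\cC^\ell}\le\eta,\qquad[\hat u]_r\le\lambda\,\|Dg^{-1}\|^r\,[u]_r+\eta .
\]
\end{lemma}

\begin{proof}
The implied constants below depend only on $f$, $r$, $R$ and the domains. Write
\[
F(v,u(v))=\big(G(v),\ \lambda u(v)+b+E(v)\big).
\]
By the chain rule, $G-g$ and $E$ are $O(\varepsilon)$ in $\cC^r$. So for small $\varepsilon$ the map $G$ has an inverse $H:\Omega'\to\Omega$, and $H-g^{-1}$ is $O(\varepsilon)$ in $\cC^r$. Put $\hat u=\lambda\,u\circ H+b+E\circ H$. The last term is $O(\varepsilon)$ in $\cC^r$.

For $1\le j\le\ell$, the derivative $D^j(u\circ H)$ is the sum of $(D^ju\circ H)(DH,\dots,DH)$ and of terms that contain a derivative of $H$ of order at least two. The latter terms are $O(\varepsilon)$ in $\cC^\alpha$. The main term differs from $D^j(u\circ g^{-1})$ by $O(\varepsilon^\alpha)$ in $\cC^0$, and $u\circ H-u\circ g^{-1}=O(\varepsilon)$. This proves the first estimate.

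For $j=\ell$, the $\alpha$-H\"older constant of the main term is at most $[u]_r\|DH\|_{\cC^0}^{\ell+\alpha}+O(\varepsilon)$. This proves the second.
\end{proof}

\end{document}
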